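# On the exact frequentist coverage of nonparametric credible bands

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cox and Freedman showed that $L^2$-credible balls of Gaussian priors fail to be confidence sets at almost every function drawn from the prior. We prove that the opposite holds for credible bands. For every Gaussian prior whose reproducing kernel Hilbert space is a Sobolev space, the ordinary supremum-norm credible band has asymptotically exact frequentist coverage at prior-almost every function, with a polynomially small error. No undersmoothing, inflation or smoothness constraint is used, and the bias is not negligible. The result holds in Gaussian regression, for hierarchical priors with unknown smoothness and scale, and, for smoothness above $d/2$, in the i.i.d. sampling model. In regression the width of the band is optimal, including the constant. The supremum norm is the only $L^p$-norm with this coverage property.

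*AMS subject classifications.* Primary 62G20; secondary 62G15, 62G08.

*Key words.* Bayesian inference, credible bands, Cox–Freedman phenomenon, Gaussian isoperimetry.

## 1. Introduction

A credible set has two probabilities attached to it: its posterior mass and its frequentist coverage. In regular parametric models the Bernstein–von Mises (BvM) theorem makes them agree asymptotically. Cox [10] and Freedman [11] found that this breaks down in the simplest nonparametric models. For a Gaussian prior in Gaussian regression, and for almost every function $f_0$ drawn from that same prior, the coverage of the $L^2$-credible ball comes arbitrarily close to zero infinitely often. The cause is the bias of the posterior mean, which is as large as the posterior spread.

Later work has taken two routes around this obstacle. Castillo and Nickl [2, 3] proved BvM theorems in norms so weak that the bias disappears. In [3] they obtain exact confidence bands by intersecting a multiscale credible set with a Hölder ball. Adaptive versions are due to Ray [15] and to Castillo and Ročková [4], and polynomial bounds on the coverage error to Yano and Kato [19]. The second route keeps the norm and makes the bias harmless, by undersmoothing the prior or inflating the radius. See [13, 17] for $L^2$-balls and [16, 18, 20] for bands. The resulting guarantees are typically conservative. Closest to our setting, Yang, Bhattacharya and Pati [18] show that the bands of undersmoothing Gaussian priors cover with more than their nominal probability.

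These results leave open the question of Cox and Freedman for the set that is drawn in practice,
$$
C_n=\{f:\|f-\hat f\|_\infty\le R_n\},\qquad \Pi(C_n\mid X)=1-\alpha, \tag{1}
$$
where $\hat f$ is the centre of the posterior. We show that for this set their conclusion is reversed. The following special case illustrates our results.

**Proposition 1.** *Let $\Pi$ be the law of Brownian motion on $[0,1]$ started from a standard normal variable, and let $f_0$ be observed in Gaussian white noise of level $n^{-1/2}$. There is $\delta>0$ such that, for $\Pi$-almost every $f_0$,*
$$
\sup_{0<\alpha<1}\big|P_{f_0}(f_0\in C_n)-(1-\alpha)\big|=O(n^{-\delta}).
$$
*If the supremum norm in (1) is replaced by the $L^p$-norm, $1\le p<\infty$, then for each $\alpha$ the coverage has lower limit $0$ and upper limit $1$, at $\Pi$-almost every $f_0$.*

We prove this for all Gaussian priors of Sobolev type, in any dimension and without stationarity. The positive statement extends to hierarchical priors, which gives adaptive bands with exact coverage, and to density estimation.

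The reason is not a BvM theorem. As a heuristic, think of the estimation error as $k$ independent sums $B_i+N_i$ of bias and noise, with $B$ determined by $f_0$. The contribution of $B$ to $\sum_i|B_i+N_i|^p$ fluctuates on the same scale as the whole sum, so the coverage of a ball depends on $f_0$. A coordinate attains the maximum only if both $B_i$ and $N_i$ are large. Polynomially many $B_i$ are large enough, and each has a polynomially small chance of being selected by the noise. The conditional law of the maximum therefore does not depend on $B$, to first order.

This effect is akin to noise sensitivity [1] and superconcentration [5, 6]. Our proof uses neither independence nor an extreme value limit. We show that the coverage is almost invariant under Cameron–Martin shifts of $f_0$. Gaussian isoperimetry then makes it almost constant, and Bayes' formula identifies the constant as $1-\alpha$. The use of anti-concentration in place of limit laws follows Chernozhukov, Chetverikov and Kato [7].

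Section 2 introduces the priors and models. Section 3 states the main theorems, Section 4 applies them to coverage and width, and Section 5 contains the proofs.

## 2. The general framework

### 2.1. Gaussian priors

Let $\mathcal X$ be $[0,1]^d$ or the $d$-dimensional torus. Let $H^s$ be the $L^2$-Sobolev space on $\mathcal X$, and $H^s_\circ$ its subspace of functions with integral zero. For $\beta>0$ put
$$
s=\beta+d/2,\qquad \sigma_n=n^{-\beta/(2\beta+d)},\qquad k_n=n\sigma_n^2=n^{d/(2s)}.
$$

**Condition 1.** $\Pi$ is a centred Gaussian measure on $C(\mathcal X)$. Its reproducing kernel Hilbert space $\mathbb H$ equals $H^s$ or $H^s_\circ$, with an equivalent norm.

Examples are Matérn processes of smoothness $\beta$ and integrated Brownian motions released at zero. Gaussian series in the trigonometric basis or a sufficiently regular wavelet basis, with variances of order $j^{-2s/d}$, also qualify.

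Let $\lambda_1\ge\lambda_2\ge\cdots$ be the positive eigenvalues of the covariance operator of $\Pi$ on $L^2$, with orthonormal eigenfunctions $e_j$. The min–max principle gives $\lambda_j\asymp j^{-2s/d}$. The functions $\sqrt{\lambda_j}e_j$ form an orthonormal basis of $\mathbb H$, and
$$
\xi=\sum_j\xi_j\sqrt{\lambda_j}\,e_j,\qquad \xi_j\ \text{i.i.d. }N(0,1),
$$
has law $\Pi$. For a bounded operator $U$ on $\mathbb H$, the series $U\xi=\sum_j\xi_j\sqrt{\lambda_j}\,Ue_j$ converges almost surely in $C(\mathcal X)$. We say that it has covariance $UU^*$.

### 2.2. Nonparametric statistical models

**2.2.1. Nonparametric regression.** We consider the white noise model
$$
dX(t)=f(t)\,dt+n^{-1/2}dW(t),\qquad t\in\mathcal X, \tag{2}
$$
and, for $\mathcal X=[0,1]$, the model
$$
X_i=f(i/n)+\varepsilon_i,\qquad \varepsilon_i\ \text{i.i.d. }N(0,1),\quad i\le n. \tag{3}
$$
Their information forms are $I(g,h)=n\int gh$ and $I(g,h)=\sum_ig(i/n)h(i/n)$.

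Let $I$ be any continuous, symmetric, nonnegative bilinear form on $C(\mathcal X)$. Define operators on $\mathbb H$ by $\langle Tg,h\rangle_{\mathbb H}=I(g,h)$ and $S=(1+T)^{-1}$. For a continuous linear functional $\ell$, define $K\ell\in\mathbb H$ by
$$
\langle K\ell,h\rangle_{\mathbb H}+I(K\ell,h)=\ell(h)\qquad\forall h\in\mathbb H .
$$
The *bias operator* on $C(\mathcal X)$ is $Bx=x-K[I(x,\cdot)]$. It coincides with $S$ on $\mathbb H$. Let $Z$ and $N$ be centred Gaussian functions with covariances $S$ and $S-S^2$, independent of $\xi$. Then
$$
B\xi+N\overset{d}{=}Z. \tag{4}
$$
In models (2) and (3), conjugacy shows that the posterior is the law of $\hat f+Z$, where $\hat f$ is the posterior mean. Under $P_{f_0}$ the error $f_0-\hat f$ has the law of $Bf_0+N$.

**2.2.2. The i.i.d. sampling setting.** Here $X=(X_1,\dots,X_n)$ is a sample from the density
$$
f_w=e^w\Big/\int_{\mathcal X}e^w, \tag{5}
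$$
and $w$ has prior $\Pi$. We write $P_0$ for the true law of $X_1$ and $P_n$ for the empirical measure.

## 3. The nonparametric Bayes approach

Let $\hat f(t)$ be the posterior median of $f(t)$. In all our models it is unique and continuous in $t$, and for a Gaussian posterior it is the posterior mean. For a positive weight function $\omega$ write $|z|_\omega=\|z/\omega\|_\infty$. Unless stated otherwise, the weights $\omega_n$ below equal $1$. We compare the posterior and sampling distribution functions
$$
F_n^X(r)=\Pi\big(|f-\hat f|_{\omega_n}\le r\mid X\big),\qquad F_n^{f_0}(r)=P_{f_0}\big(|f_0-\hat f|_{\omega_n}\le r\big).
$$

**Definition 1.** The posterior is *calibrated at* $f_0$ if there are $\delta>0$ and nonrandom continuous distribution functions $F_n$ such that, for all large $n$,
$$
\|F_n^{f_0}-F_n\|_\infty\le n^{-\delta},\qquad P_{f_0}\big(\|F_n^X-F_n\|_\infty>n^{-\delta}\big)\le n^{-\delta}.
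$$

### 3.1. Gaussian regression case

**Theorem 1.** *Let $\Pi$ satisfy Condition 1 and consider model (2) or (3). Let $\omega_n=1$, or let $\sigma_n\omega_n(t)$ be the posterior standard deviation of $f(t)$. Then the posterior is calibrated at $\Pi$-almost every $f_0$, with an exponent $\delta$ that does not depend on $f_0$.*

The bias is not small here: in model (2), $E\|B\xi\|_2^2\asymp E\|Z\|_2^2\asymp\sigma_n^2$. It destroys the coverage of every other $L^p$-ball. For $p=2$ this is the phenomenon found in [10, 11].

**Theorem 2.** *Let $\Pi$ satisfy Condition 1 and consider model (2). Let $1\le p<\infty$ and $0<\alpha<1$. Let $c_n(f_0)$ be the coverage of the $L^p$-ball with centre $\hat f$ and posterior mass $1-\alpha$. Then, for $\Pi$-almost every $f_0$,*
$$
\liminf_n c_n(f_0)=0,\qquad \limsup_nc_n(f_0)=1 .
$$

### 3.2. Hierarchical priors

Let $\Theta=[a_1,a_2]\times[\beta_1,\beta_2]$ be a nondegenerate rectangle with $\beta_1>0$. For $\tau=(a,\beta)\in\Theta$ let $\Pi_\tau$ be the law of
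$$
\sum_j\sqrt{\lambda_j(\tau)}\,\xi_je_j,\qquad \lambda_j(\tau)=e^aj^{-1-2\beta/d}.
$$
Here $(e_j)$ is a fixed orthonormal basis of $L^2$ for which each $\Pi_\tau$ satisfies Condition 1 with its own $\beta$. The trigonometric basis and sufficiently regular wavelet bases, ordered by frequency, have this property.

**Theorem 3.** *Consider model (2) with prior $\int\Pi_\tau\,d\pi(\tau)$, where $\pi$ has a density on $\Theta$ bounded away from zero. For every $\tau_0\in\Theta$, the posterior is calibrated at $\Pi_{\tau_0}$-almost every $f_0$.*

### 3.3. Sampling model case

**Theorem 4.** *Consider model (5), where $\Pi$ satisfies Condition 1 with $\beta>d/2$. For $\Pi$-almost every $w_0$, the posterior distribution of the density is calibrated at $f_0=f_{w_0}$.*

## 4. Some applications

### 4.1. Confidence bands for $f$

Let $R_n$ be the $(1-\alpha)$-quantile of $F_n^X$, and let $C_n=\{f:|f-\hat f|_{\omega_n}\le R_n\}$.

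**Corollary 1.** *In the settings of Theorems 1, 3 and 4, for almost every $f_0$ as specified there, and for all large $n$,*
$$
\sup_{0<\alpha<1}\big|P_{f_0}(f_0\in C_n)-(1-\alpha)\big|\le4n^{-\delta}.
$$
*For fixed $\alpha$ we have $R_n\asymp n^{-\beta/(2\beta+d)}\sqrt{\log n}$ with probability tending to one. In Theorem 3, $\beta$ is the smoothness in $\tau_0$.*

*Proof.* Choose $r_\pm$ with $F_n(r_\pm)=1-\alpha\pm2n^{-\delta}$. If one of them does not exist, the corresponding bound is trivial. With probability at least $1-n^{-\delta}$ we have $r_-\le R_n\le r_+$. The coverage therefore lies between $F_n^{f_0}(r_-)-n^{-\delta}$ and $F_n^{f_0}(r_+)+n^{-\delta}$, which gives the first claim.

In each proof below, $F_n$ is the distribution function of a Gaussian supremum. By Lemma 1 its mean is of order $\sigma_n\sqrt{\log n}$ and its fluctuations are $O(\sigma_n)$. This gives the second claim. $\square$

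Proposition 1 follows from Corollary 1 and Theorem 2 with $\beta=1/2$.

### 4.2. Optimal diameter and adaptation

In the regression models put $m_n(\Pi)=E\|Z\|_\infty$, and take $\omega_n=1$.

**Proposition 2.** *Fix $\alpha$.*

(i) *In Theorem 1, $R_n/m_n(\Pi)\to1$. In Theorem 3, $R_n/m_n(\Pi_{\tau_0})\to1$ in $P_{f_0}$-probability for $\Pi_{\tau_0}$-almost every $f_0$.*

(ii) *Let $\Pi$ satisfy Condition 1, let $\varepsilon>0$, and let $\tilde f_n\pm\tilde R_n$ be any sequence of bands computed from the data. The set of $f_0$ at which both*
$$
\liminf_nP_{f_0}(\|f_0-\tilde f_n\|_\infty\le\tilde R_n)>0\quad\text{and}\quad P_{f_0}\big(\tilde R_n\le(1-\varepsilon)m_n(\Pi)\big)\to1
$$
*hold is $\Pi$-null.*

*Proof.* By Lemma 1 and Gaussian concentration, $\|Z\|_\infty/m_n\to1$ in probability. In Theorem 3, $F_n$ is the distribution function of $\|Z\|_\infty$ for the prior $\Pi_{\tau_0}$. This gives (i). Anderson's inequality, applied to the posterior, gives
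$$
\int P_{f}\big(\|f-\tilde f_n\|_\infty\le(1-\varepsilon)m_n\big)\,d\Pi(f)\le P\big(\|Z\|_\infty\le(1-\varepsilon)m_n\big)\to0,
$$
and (ii) follows from Fatou's lemma. $\square$

Thus the hierarchical band attains the best possible width, with the exact constant, without knowledge of the smoothness or the scale.

**Remark 1 (Scope).** Like the theorems of Cox and Freedman, ours concern almost every function. They do not give coverage uniformly over a Hölder ball, as the bands of [3] do at each fixed Hölder function of known smoothness. Some exceptional set is unavoidable for adaptive bands, by Low's theorem [14]. We have not optimised $\delta$, and in Theorem 4 it may depend on $f_0$. The sampling model with $\beta\le d/2$ is not covered.

## 5. Proofs

We write $\sigma=\sigma_n$ and $k=k_n$, and take $n$ large. Constants $c,C>0$ do not depend on $n$ and may change from line to line. For the standard Gaussian inequalities used below, see [12, Chapter 2].

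For real random variables, $V\approx V'$ means that their distribution functions differ uniformly by at most $n^{-c}$. An event has *overwhelming probability* if its complement has probability $O(n^{-4})$. A random function is *negligible* if its supremum norm is at most $n^{-c}\sigma$ with overwhelming probability.

Suppose $\mathcal E_n$ has overwhelming probability under the joint law of a random $f_0$, the data and a posterior draw. By Markov's inequality and the Borel–Cantelli lemma, almost every $f_0$ satisfies
$$
E_{f_0}\Pi(\mathcal E_n^c\mid X)\le n^{-2}\quad\text{for all large }n. \tag{6}
$$

### 5.1. Local estimates

For a real *level* $n\ge2$ define
$$
\|h\|_{(n)}^2=\|h\|_{\mathbb H}^2+n\|h\|_2^2,\qquad \|\ell\|_*=\sup\{\ell(h):h\in\mathbb H,\ \|h\|_{(n)}\le1\}.
$$
A centred Gaussian function $Y$ has *size* $\theta$ if $\operatorname{Var}\ell(Y)\le\theta^2\|\ell\|_*^2$ for all $\ell$. This holds for $Y=U\xi$ if $\|Uh\|_{(n)}\le\theta\|h\|_{\mathbb H}$ for all $h$. It implies
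$$
\operatorname{Var}\int gY\le\theta^2\|g\|_2^2/n\qquad\forall g\in L^2. \tag{7}
$$

Fix $A\ge1$. A pair $(I,\omega)$ is *admissible* if $\omega$ is continuous and
$$
A^{-1}n\|h\|_2^2\le I(h,h)\le An\|h\|_2^2\quad(h\in\mathbb H),\qquad A^{-1}\le\omega\le A .
$$
In Sections 5.1 and 5.2 all constants depend only on $\Pi$ and $A$. For admissible $I$,
$$
\operatorname{Var}\ell(Z)=\sup_{h\ne0}\frac{\ell(h)^2}{\|h\|_{\mathbb H}^2+I(h,h)}\asymp\|\ell\|_*^2,\qquad\|K\ell\|_{(n)}\le C\|\ell\|_*. \tag{8}
$$
So a Gaussian function with covariance at most $\theta^2S$ has size $C\theta$. In particular $Z$, $N$ and $B\xi$ have size $C$.

Divide $\mathcal X$ into $\lceil k^{1/d}\rceil^d$ congruent closed cubes $Q$, called *cells*, of side $\epsilon\asymp k^{-1/d}$. Fix $0<\gamma<\min(\beta,1)/2$ and set
$$
[h]_Q=\sup_Q|h|+\sup_{t\ne t'\in Q}\frac{|h(t)-h(t')|}{(|t-t'|/\epsilon)^\gamma}.
$$

**Lemma 1.**

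(i) *For $h\in\mathbb H$, $\ \sum_Q[h]_Q^2\le C\sigma^2\|h\|_{(n)}^2$.*

(ii) *If $Y$ has size $\theta$, then $P([Y]_Q>C\theta\sigma(1+x))\le e^{-x^2}$ for all $Q$ and $x\ge0$. Hence $\max_Q[Y]_Q$ is at most $C\theta\sigma\sqrt{\log n}$, both in expectation and with probability $1-n^{-5}$.*

(iii) *If $I$ is admissible, then $\operatorname{Var}Z(t)\ge\operatorname{Var}N(t)\ge c\sigma^2$ for all $t$, and $E\|Z\|_\infty\ge c\sigma\sqrt{\log n}$.*

(iv) *Let $0\le J\le n^L$, and let $Y$ be centred Gaussian with covariance at most that of $\sum_{j>J}\xi_j\sqrt{\lambda_j}e_j$. Then $\|Y\|_\infty\le C_L(1+J)^{-\beta/d}\sqrt{\log n}$ with probability $1-n^{-5}$.*

*Proof.* (i) Let $|h|_{s,Q}$ be the top-order Sobolev–Slobodeckij seminorm on $Q$. Rescaling the Sobolev embedding on the unit cube gives
$$
[h]_Q^2\le C\big(\epsilon^{-d}\|h\|_{L^2(Q)}^2+\epsilon^{2s-d}|h|_{s,Q}^2\big).
$$
We have $\epsilon^{-d}\asymp n\sigma^2$, $\epsilon^{2s-d}\asymp\sigma^2$ and $\sum_Q|h|_{s,Q}^2\le C\|h\|_{\mathbb H}^2$. Summing over $Q$ proves (i). The same proof works with $2\gamma$ in place of $\gamma$.

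(ii) By (i), $\operatorname{Var}Y(t)\le C\theta^2\sigma^2$, and on a cell
$$
\operatorname{Var}(Y(t)-Y(t'))\le C\theta^2\sigma^2(|t-t'|/\epsilon)^{4\gamma}.
$$
Kolmogorov's criterion gives $E[Y]_Q\le C\theta\sigma$. Gaussian concentration for the seminorm $[\cdot]_Q$, followed by a union bound, gives (ii).

(iii) Let $\psi$ be smooth and supported in the open unit ball, with $\psi(0)=1$. Let $h_t$ be $\psi((\cdot-t)/\epsilon)$ minus its integral over $\mathcal X$. Then $h_t\in\mathbb H$, $\|h_t\|_{(n)}\le C/\sigma$ and $h_t(t)\ge1/2$. Also $h_t(t)-h_t(t')=1$ when $|t-t'|\ge\epsilon$. By (8), $Z(t)$ and $Z(t)-Z(t')$ have variances at least $c\sigma^2$. Sudakov's minoration on a grid of mesh $\epsilon$ gives the bound on $E\|Z\|_\infty$.

Now let $g=K\delta_t$. Then
$$
g(t)=\|g\|_{\mathbb H}^2+I(g,g)=\operatorname{Var}Z(t)\asymp\sigma^2,\qquad \operatorname{Var}N(t)=I(g,g).
$$
Part (i) at level $Ln$ gives
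$$
c\sigma^4\le g(t)^2\le CL^{-\beta/s}\sigma^2\big(\sigma^2+L\operatorname{Var}N(t)\big).
$$
Taking $L$ to be a large constant yields $\operatorname{Var}N(t)\ge c\sigma^2$.

(iv) Put $n'=2(1+J)^{2s/d}$. For $j>J$ we have $\lambda_j\le C\lambda_j/(1+n'\lambda_j)$, so $Y$ has size $C$ at level $n'$. Apply the tail bound of (ii) at that level, with $x=C_L\sqrt{\log n}$. $\square$

We use Nazarov's inequality in the form of [9, Theorem 1]. If $Y$ is centred Gaussian in $\mathbb R^p$ with all variances at least $v^2$, then for $y\in\mathbb R^p$ and $x>0$,
$$
P(Y_j\le y_j+x\ \forall j)-P(Y_j\le y_j\ \forall j)\le (x/v)\big(\sqrt{2\log p}+2\big).
$$

**Lemma 2.** *Let $I$ be admissible and $Y\in\{Z,N\}$. For all functions $l,u:\mathcal X\to[-\infty,\infty]$ and all $\eta\ge1/n$,*
$$
P(l-\eta\sigma\le Y\le u+\eta\sigma)-P(l\le Y\le u)\le C\eta\sqrt{\log n}.
$$

*Proof.* Subdivide the cells into $p\le n^C$ *fine cubes* of side at most $\epsilon n^{-3/\gamma}$, with centres $t_j$. Let $l_j$ be the supremum of $l$ and $u_j$ the infimum of $u$ on the $j$th fine cube. By Lemma 1(ii), with overwhelming probability $Y$ oscillates by at most $\sigma/n$ on each fine cube.

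On that event, the first event in the lemma implies $l_j-2\eta\sigma\le Y(t_j)\le u_j+2\eta\sigma$ for all $j$. The second is implied by $l_j+\eta\sigma\le Y(t_j)\le u_j-\eta\sigma$ for all $j$. Apply Nazarov's inequality to $(Y(t_j),-Y(t_j))_j$, using Lemma 1(iii). $\square$

Lemma 2 has the following consequence. Let $Y\in\{Z,N\}$, and let $b$ be nonrandom with $\|b\|_\infty\le\sigma\log n$. Suppose that $\|\omega'/\omega-1\|_\infty\le n^{-c}$, and that $\|Y'-b-Y\|_\infty\le n^{-c}\sigma$ outside an event of probability $n^{-c}$. Then
$$
|Y'|_{\omega'}\approx|b+Y|_\omega. \tag{9}
$$
Indeed, outside an event of probability $n^{-c}+n^{-5}$ the two norms differ by at most $Cn^{-c}\sigma\log n$. Lemma 2 bounds the probability that $|b+Y|_\omega$ falls in an interval of that length.

**Lemma 3.** *Let $I$ be admissible. Let $I'$ be another information form with $|I(h,h)-I'(h,h)|\le\eta\|h\|_{(n)}^2$ on $\mathbb H$, for sufficiently small $\eta$. Then:*

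- *$(1-C\eta)S\le S'\le(1+C\eta)S$;*
- *$(B-B')\xi$ has size $C\eta$;*
- *there are couplings in which $Z-Z'$ and $N-N'$ have size $C\sqrt\eta$.*

*Proof.* The operator $\Delta=S^{1/2}(T'-T)S^{1/2}$ has norm at most $C\eta$, and
$$
S'=S^{1/2}(1+\Delta)^{-1}S^{1/2}=S^{1/2}(1+V)S^{1/2},\qquad\|V\|\le C\eta.
$$
This gives the first claim. It also shows that $(S-S')\xi$ has covariance $S^{1/2}VSVS^{1/2}\le C\eta^2S$.

The covariances of $Z,Z',N,N'$ have the form $S^{1/2}WS^{1/2}$ with $W\ge0$ equal, respectively, to
$$
1,\qquad 1+V,\qquad 1-S,\qquad (1+V)-(1+V)S(1+V).
$$
Realise each variable as $S^{1/2}W^{1/2}\xi$. The last claim follows from $\|W^{1/2}-W'^{1/2}\|\le\|W-W'\|^{1/2}$. $\square$

### 5.2. A concentration inequality for the coverage

Fix an admissible pair $(I,\omega)$ and put $m=E|Z|_\omega\asymp\sigma\sqrt{\log n}$. We first show that the bias alone stays a fixed fraction away from the edge of the band.

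**Lemma 4.** *There is a constant $\kappa>0$ with $E|B\xi|_\omega\le(1-3\kappa)m$.*

*Proof.* Let $Z_L$ have covariance $S_L=(1+LT)^{-1}$. The form $LI$ is admissible at level $Ln$. By Lemma 1 we can therefore fix a constant $L>1$ with $E|Z_L|_\omega\le m/2$. For $x\ge0$,
$$
\frac1{(1+x)^2}\le\Big(1-\frac1L\Big)\frac1{1+x}+\frac1L\cdot\frac1{1+Lx}.
$$
With $\vartheta=(1-1/L)^{1/2}$, this gives $S^2\le S_L+\vartheta^2(S-S_L)$.

Write $Z=Z_L+Y$, where $Y$ is independent of $Z_L$ and has covariance $S-S_L$. Anderson's inequality and convexity give
$$
E|B\xi|_\omega\le E|Z_L+\vartheta Y|_\omega\le\vartheta E|Z|_\omega+(1-\vartheta)E|Z_L|_\omega\le\frac{1+\vartheta}2\,m.\qquad\square
$$

The next result is the core of the paper.

**Proposition 3.** *Let $g_r(f)=P(|Bf+N|_\omega\le r)$ and $F(r)=P(|Z|_\omega\le r)$. There is $\delta_0>0$, depending only on $\Pi$ and $A$, such that*
$$
\int\sup_r|g_r(f)-F(r)|\,d\Pi(f)\le n^{-\delta_0}.
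$$

*Proof.* By (4), $\int g_r\,d\Pi=F(r)$. Put $\mathcal B=\{f:|Bf|_\omega\le(1-2\kappa)m\}$. Lemma 4 and Gaussian concentration give
$$
\Pi(\mathcal B^c)\le n^{-c},\qquad F((1-\kappa)m)\le n^{-c}.
$$
For $r<(1-\kappa)m$ it follows that $\int|g_r-F(r)|\,d\Pi\le2F(r)\le2n^{-c}$. In the first two steps we fix $r\ge(1-\kappa)m$.

*Step 1: invariance under shifts.* Let $f\in\mathcal B$ and $\|h\|_{\mathbb H}\le\varrho:=a_0\sqrt{\log n}$, where $a_0$ is a small constant. The function $b=Bh=Sh$ satisfies
$$
\|b\|_{\mathbb H}^2+I(b,b)=\langle Sh,h\rangle_{\mathbb H}\le\varrho^2.
$$
Lemma 1(i) then gives
$$
\sum_Q[b]_Q^2\le C\sigma^2\varrho^2. \tag{10}
$$
We choose $a_0$ so small that (10) implies $|b|_\omega\le\kappa m/2$.

By Lemma 1(ii) there is $c_1\in(0,1)$ such that $P(\sup_Q|N|/\omega>\kappa m/2)\le n^{-c_1}$ for every cell. Put $\eta=n^{-c_1/3}$, and let $D$ be the union of the cells on which $\sup|b|>\eta\sigma$. By (10) there are at most $C\varrho^2\eta^{-2}$ such cells. Hence, outside an event of probability $C\varrho^2\eta^{-2}n^{-c_1}$, we have $|N|\le\kappa m\omega/2$ on $D$. In that case
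$$
\max\big(|Bf+N|,\ |Bf+b+N|\big)\le(1-\kappa)m\,\omega\le r\omega\quad\text{on }D.
$$
So the constraints on $D$ can be dropped from both $g_r(f)$ and $g_r(f+h)$, at the cost of that probability.

Off $D$ we have $|b|\le\eta\sigma$. Lemma 2, with $l=-\infty$ and $u=\infty$ on $D$, now gives
$$
|g_r(f+h)-g_r(f)|\le C\varrho^2\eta^{-2}n^{-c_1}+C\eta\sqrt{\log n}\le n^{-c_1/4}. \tag{11}
$$

*Step 2: isoperimetry.* Let $\bar g_r$ be a median of $g_r$ under $\Pi$. Each of the sets $\mathcal B\cap\{g_r\le\bar g_r\}$ and $\mathcal B\cap\{g_r\ge\bar g_r\}$ has mass at least $1/4$. By Borell's isoperimetric inequality, their enlargements by the $\mathbb H$-ball of radius $\varrho$ have mass at least $1-e^{-\varrho^2/4}=1-n^{-a_0^2/4}$.

On the intersection of the two enlargements, (11) gives $|g_r-\bar g_r|\le n^{-c_1/4}$. Since $0\le g_r\le1$ and $g_r$ has mean $F(r)$, it follows that $\int|g_r-F(r)|\,d\Pi\le n^{-c}$.

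*Step 3: uniformity in $r$.* We have shown that $\sup_r\int|g_r-F(r)|\,d\Pi\le n^{-c_2}$ for some $c_2>0$. The function $F$ is continuous. Let $q=\lceil n^{c_2/2}\rceil$ and choose $r_i$ with $F(r_i)=i/q$ for $0<i<q$. By monotonicity,
$$
\sup_r|g_r-F(r)|\le\frac1q+\sum_i|g_{r_i}-F(r_i)|.
$$
Integrating completes the proof. $\square$

### 5.3. Proof of Theorem 1

Fix an integer $M>4/\delta_0$, and let $\bar n$ be the largest $M$th power not exceeding $n$. Then
$$
0\le n/\bar n-1\le Cn^{-1/M},
$$
and the sum of $\bar n^{-\delta_0/2}$ over the distinct values of $\bar n$ is finite.

Let $I(g,h)=\bar n\int gh$. Let $\omega=1$ or $\omega(t)=(\operatorname{Var}Z(t))^{1/2}/\sigma_{\bar n}$, according to the choice of $\omega_n$. By Lemma 1 this pair is admissible. Proposition 3, Markov's inequality and the Borel–Cantelli lemma give, for almost every $f_0$ and all large $n$,
$$
|Bf_0+N|_\omega\approx|Z|_\omega. \tag{12}
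$$

Let $I'$ be the actual information form at sample size $n$. We claim that it satisfies the hypothesis of Lemma 3 with $\eta=n^{-c}$. This is clear in model (2). In model (3), each interval $[(i-1)/n,i/n]$ meets at most three cells, and each cell meets at most $Cn/k$ intervals. Lemma 1(i) therefore gives
$$
\Big|\sum_ih(i/n)^2-n\int h^2\Big|\le C\frac nk\Big(\frac kn\Big)^\gamma\sum_Q[h]_Q^2\le C\Big(\frac kn\Big)^\gamma\|h\|_{(n)}^2,
$$
which proves the claim.

By Lemmas 3 and 1(ii), $Z-Z'$ and $N-N'$ are negligible in suitable couplings, and $\omega_n/\omega=1+O(n^{-c})$. The same lemmas and Borel–Cantelli show that almost every $f_0$ eventually satisfies
$$
\|(B-B')f_0\|_\infty\le n^{-c}\sigma,\qquad\|Bf_0\|_\infty\le C\sigma\sqrt{\log n}.
$$
Now (9) and (12) give
$$
|B'f_0+N'|_{\omega_n}\approx|Bf_0+N|_\omega\approx|Z|_\omega\approx|Z'|_{\omega_n}.
$$
The two outer variables have distribution functions $F_n^{f_0}$ and $F_n^X$. None of the exponents depends on $f_0$, so the theorem follows. $\square$

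### 5.4. Proof of Theorem 2

For $y\in\mathbb R$, let $\Pi_{n,y}$ be obtained from $\Pi$ by multiplying $\lambda_j$ by $1+y/\sqrt k$ for $k<j\le2k$. We take $n$ so large that $|y|\le\sqrt k/2$. If $f\sim\Pi_{n,y}$, then $Z_y=Bf+N$ is centred Gaussian, and its covariance operator on $L^2$ has norm at most $2/n$. Its pointwise variance is $v(t)+yu(t)/\sqrt k$, where
$$
v(t)=\operatorname{Var}Z(t)\asymp\sigma^2,\qquad u(t)=\sum_{k<j\le2k}\frac{\lambda_je_j(t)^2}{(1+n\lambda_j)^2}\le v(t),\qquad\int u\asymp\sigma^2.
$$

Put $\varsigma=\sigma^p/\sqrt k$. The mean $E\|Z_y\|_p^p$ is a constant multiple of $\int(v+yu/\sqrt k)^{p/2}$. Hence $E\|Z_y\|_p^p-E\|Z\|_p^p$ has the sign of $y$, and modulus at least $c|y|\varsigma$. The Gaussian Poincaré inequality gives
$$
\operatorname{Var}\|Z_y\|_p^p\le\frac{2p^2}n\,E\int|Z_y|^{2p-2}\le C\varsigma^2.
$$
These constants do not depend on $y$.

By Chebyshev's inequality, the $p$th power of the credible radius is within $C_\alpha\varsigma$ of $E\|Z\|_p^p$. A second application gives, for large $y>0$ and all large $n$,
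$$
\int c_n\,d\Pi_{n,y}\le C/y^2,\qquad\int(1-c_n)\,d\Pi_{n,-y}\le C/y^2. \tag{13}
$$

For fixed $y$, the density $d\Pi_{n,y}/d\Pi$ has second moment at most $(1-y^2/k)^{-k}$, which is bounded in $n$. It is also independent of the first $\lfloor k\rfloor$ coordinates. Approximation by cylinder sets shows that $\Pi_{n,y}(\mathcal E)\to\Pi(\mathcal E)$ for every Borel set $\mathcal E$.

Take $\mathcal E=\{c_n\ge\varepsilon\ \forall n\ge n_0\}$. Then (13) gives $\Pi(\mathcal E)\le C/(\varepsilon y^2)$. Letting $y\to\infty$ shows that $\Pi(\mathcal E)=0$ for all $\varepsilon$ and $n_0$. So $\liminf c_n=0$ almost surely. The same argument for $1-c_n$ gives the upper limit. $\square$

### 5.5. Proof of Theorem 3

The following criterion will also be used for Theorem 4.

**Lemma 5.** *Fix $f_0$. Suppose that for all large $n$ there are an admissible pair $(I,\omega)$ and a random function $\mu$, depending on $X$ and $f_0$, with the following properties.*

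(a) *Outside an event of $P_{f_0}$-probability $n^{-c}$, a posterior draw $f$ can be coupled with $Z$ so that $\|f-\mu-Z/\omega\|_\infty\le n^{-c}\sigma$ with probability at least $1-n^{-c}$.*

(b) *Under $P_{f_0}$, $\ \|f_0-\mu\|_\infty\approx|Z|_\omega$.*

*Then the posterior is calibrated at $f_0$, with $F_n$ the distribution function of $|Z|_\omega$.*

*Proof.* Each $Z(t)/\omega(t)$ is centred normal with standard deviation of order $\sigma$. On the event in (a), the posterior median of $f(t)$ is therefore within $Cn^{-c}\sigma$ of $\mu(t)$, for every $t$. So $\mu$ can be replaced by $\hat f$ in (a) and (b), with an error of that order. Lemma 2 gives $F_n(r+\eta\sigma)-F_n(r)\le C\eta\sqrt{\log n}$ for $\eta\ge1/n$, and both requirements of Definition 1 follow. $\square$

In the rest of this subsection, $\sigma$ and sizes refer to the prior $\Pi_{\tau_0}$, and $\lambda_j^0=\lambda_j(\tau_0)$. Let $\mathbb P_\tau$ be the law of $X$ when $f\sim\Pi_\tau$. Under it, the coefficients $X_j=\int e_j\,dX$ are independent $N(0,\lambda_j(\tau)+1/n)$.

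*Step 1: the hyperparameter.* Let $J=\lfloor n^c\rfloor$, with $c$ so small that $n\lambda_j(\tau)\ge\sqrt n$ for all $j\le4J$ and $\tau\in\Theta$. For these $j$, under $\mathbb P_\tau$,
$$
\log X_j^2=a-(1+2\beta/d)\log j+O(n^{-1/2})+\log\zeta_j^2,\qquad\zeta_j\ \text{i.i.d. }N(0,1).
$$
Average over $J<j\le2J$ and over $2J<j\le4J$. The two averages of $\log j$ differ by $\log2+o(1)$, and $\log\zeta_j^2$ is subexponential. Solving the two resulting linear equations gives an estimator $\hat\tau$. By Bernstein's inequality, for some $\eta=n^{-c}$,
$$
\sup_\tau\mathbb P_\tau(|\hat\tau-\tau|>\eta/2)\le e^{-n^{c}}.
$$
Hence $\pi(|\tau-\hat\tau|>\eta/2\mid X)$ has expectation at most $e^{-n^c}$ under $\int\mathbb P_\tau\,d\pi(\tau)$.

The set $U_0=\{\tau\in\Theta:|\tau-\tau_0|\le n^{-5}\}$ has prior mass at least $cn^{-10}$. Since $|\lambda_j(\tau)-\lambda_j^0|\le C|\tau-\tau_0|/j$, the Kullback–Leibler divergence of $\mathbb P_\tau$ from $\mathbb P_{\tau_0}$ is at most $Cn^{-8}$ on $U_0$. By Pinsker's inequality, $\mathbb P_{\tau_0}$ is within $Cn^{-4}$ in total variation of the normalised mixture over $U_0$. That mixture is at most $Cn^{10}\int\mathbb P_\tau\,d\pi$. Therefore, with $U=\{\tau\in\Theta:|\tau-\tau_0|_\infty\le\eta\}$,
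$$
\mathbb E_{\tau_0}\pi(U^c\mid X)=O(n^{-4}). \tag{14}
$$

*Step 2: the centre.* Given $\tau$, the posterior mean is $\hat f_\tau=\sum_j\phi_j(\tau)X_je_j$, where $\phi_j=n\lambda_j/(1+n\lambda_j)$. For $\partial\in\{\partial_a,\partial_\beta,\partial_a\partial_\beta\}$,
$$
|\partial\phi_j|\le C(1+\log j)\frac{n\lambda_j}{(1+n\lambda_j)^2}.
$$
Let $\tau\in U$. For $j\le n$ we have $\lambda_j(\tau)\asymp\lambda_j^0$. For $j>n$ we have $\lambda_j(\tau)\le C\lambda_j^0j^{2\eta/d}$ and $n\lambda_j^0\le Cj^{-2\beta_1/d}$. In both cases
$$
(\partial\phi_j)^2\Big(\lambda_j^0+\frac1n\Big)\le C\log^2n\,\frac{\lambda_j^0}{1+n\lambda_j^0}.
$$
Thus $\partial\hat f_\tau$ has size $C\log n$ under $\mathbb P_{\tau_0}$.

By the fundamental theorem of calculus, $\sup_{\tau\in U}\|\hat f_\tau-\hat f_{\tau_0}\|_\infty$ is bounded by a sum of three integrals. They are those of $\|\partial_a\hat f_\tau\|_\infty$ and $\|\partial_\beta\hat f_\tau\|_\infty$ over the two coordinate segments of $U$ through $\tau_0$, and that of $\|\partial_a\partial_\beta\hat f_\tau\|_\infty$ over $U$. By Lemma 1(ii), the $q$th moment of this sum is at most $(C_q\eta\sigma\log^2n)^q$. Taking $q$ large shows that the supremum is negligible.

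*Step 3: the spread.* Given $\tau$, the centred posterior is the law of
$$
Z_\tau=\sum_j\Big(\frac{\lambda_j(\tau)}{1+n\lambda_j(\tau)}\Big)^{1/2}\xi_je_j.
$$
We use the same $\xi_j$ for all $\tau$. For $\tau\in U$ and fixed $L$, the part of $Z_\tau-Z_{\tau_0}$ with $j\le n^L$ has size $C\eta\log n$. The remaining parts of $Z_\tau$ and $Z_{\tau_0}$ are negligible when $L$ is large, by Lemma 1(iv) applied to the prior $\Pi_{(a_2,\beta_1)}$. These bounds are uniform in $\tau\in U$.

Steps 1–3 and (6) verify Lemma 5(a) for $\Pi_{\tau_0}$-almost every $f_0$, with $\mu=\hat f_{\tau_0}$, $Z=Z_{\tau_0}$ and $\omega=1$. Condition (b) is Theorem 1 for the prior $\Pi_{\tau_0}$. $\square$

### 5.6. Proof of Theorem 4

Replacing $w$ by $w-\int w$ does not change $f_w$, so we may assume that $\mathbb H=H^s_\circ$. Since $\beta>d/2$, we have $\sqrt n\sigma^2=n^{-\nu}$ for some $\nu>0$. Put $\rho=n^{\nu/4}\sigma$.

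Write $w^j$ for the $j$th partial sum of the eigenfunction expansion of $w_0$. These sums converge uniformly almost surely. It is therefore enough to work on $\Omega=\{\sup_j\|w^j\|_\infty\le A_0\}$ for a fixed $A_0$.

For $\|v\|_\infty\le A_0$ put $I_v(g,h)=n\operatorname{Cov}_{f_v}(g,h)$ and $\omega_v=1/f_v$. For other $v$, use the pair belonging to the zero function. All these pairs are admissible with a common $A$. We write $K_v,B_v$ for the operators of $I_v$, and $I,K,B,Z,N$ for the objects belonging to $v=w_0$.

The new difficulty is that $B$ now depends on the function to which it is applied.

*Step 1: decoupling the bias.* We show that for almost every $w_0\in\Omega$ and all large $n$,
$$
\|Bw_0\|_\infty\le C\sigma\sqrt{\log n},\qquad|P_0Bw_0|\le n^{-c}\sigma,\qquad\|f_0(Bw_0+N)\|_\infty\approx\|f_0Z\|_\infty. \tag{15}
$$

We need two deterministic bounds. The definition of the bias operator gives
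$$
B_vx-B_{v'}x=K_v\big[(I_{v'}-I_v)(B_{v'}x,\cdot)\big].
$$
For $\|v\|_\infty,\|v'\|_\infty\le A_0$ we also have $|(I_v-I_{v'})(g,h)|\le Cn\|v-v'\|_\infty\|g\|_2\|h\|_2$. By (8) and Lemma 1(i),
$$
\|B_vx-B_{v'}x\|_\infty\le C\sigma\sqrt n\,\|v-v'\|_\infty\|B_{v'}x\|_2. \tag{16}
$$
Next, let $x\in\operatorname{span}(e_1,\dots,e_j)$. Then $\langle x,h\rangle_{\mathbb H}\le\lambda_j^{-1/2}\|x\|_{\mathbb H}\|h\|_2$, and $B_vx=K_v[\langle x,\cdot\rangle_{\mathbb H}]$. So (8) gives
$$
\|B_vx\|_{(n)}\le C(n\lambda_j)^{-1/2}\|x\|_{\mathbb H}. \tag{17}
$$
The same bound holds for any admissible form.

Define $\bar n$ as in Section 5.3, using the exponent $\delta_0$ for the present $A$. Let $J$ be a power of two, depending only on $\bar n$, such that $\bar n\lambda_J\asymp\bar n^{\nu/2}$. Put $v=w^J$. Since $J^{-\beta/d}\asymp\sigma n^{\nu\beta/(4s)}$ and $\beta<s$, Lemma 1(iv) gives $\|w_0-v\|_\infty\le\rho$ with overwhelming probability.

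Let $\bar B,\bar Z,\bar N$ belong to the form $(\bar n/n)I_v$, which depends on $n$ only through $\bar n$. Let $v^\sharp$ be the $J$th partial sum of an independent copy of $w_0$, and set $\tilde w=w_0-v+v^\sharp$. Then $\tilde w$ has law $\Pi$ and is independent of $v$. We have
$$
Bw_0-\bar B\tilde w=Bv+(B-B_v)(w_0-v)+(B_v-\bar B)(w_0-v)-\bar Bv^\sharp. \tag{18}
$$
We check that each term on the right is negligible on $\Omega$.

- Given $v$, the last term has size $Cn^{-\nu/4}$, by (17).
- Given $v$, the third term has size $n^{-c}$, by Lemma 3. Here we use that the covariance of $w_0-v$ is at most that of $\xi$.
- Given $v$, the function $B_v(w_0-v)$ has size $C$. By (16), the second term is at most $C\rho\sqrt n\sigma^2\sqrt{\log n}=C\sigma n^{-3\nu/4}\sqrt{\log n}$ with overwhelming probability.

For the first term, write $v=\sum_jx_j$, where $j\in\{1,2,4,\dots,J\}$, $x_j=w^j-v_j$ and $v_j=w^{\lfloor j/2\rfloor}$. Given $v_j$, the function $B_{v_j}x_j$ is Gaussian, and has size $Cn^{-\nu/4}$ by (17). With overwhelming probability we have, for all these $j$,
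$$
\|x_j\|_{\mathbb H}\le C\sqrt{j\log n},\qquad\|w_0-v_j\|_\infty\le Cj^{-\beta/d}\sqrt{\log n}.
$$
Then (16) and (17) give
$$
\|(B-B_{v_j})x_j\|_\infty\le C\sigma n^{-\nu/4}j^{1/2-\beta/d}\log n\le C\sigma n^{-\nu/4}\log n.
$$
There are $O(\log n)$ blocks, so $Bv$ is negligible.

Given $v$, the function $\bar B\tilde w$ has size $C$. With overwhelming probability its supremum norm is at most $C\sigma\sqrt{\log n}$. By (7), $\int\omega_v^{-1}\bar B\tilde w$ is negligible. On $\Omega$, with overwhelming probability, $f_0\omega_v=1+O(\rho)$. Together with (18) and Borel–Cantelli, this proves the first two claims of (15).

Finally, apply Proposition 3 conditionally on $v$, and Borel–Cantelli along $\bar n$. Almost surely, for all large $n$,
$$
|\bar B\tilde w+\bar N|_{\omega_v}\approx|\bar Z|_{\omega_v}.
$$
Lemma 3 applies to the forms $(\bar n/n)I_v$ and $I$ with $\eta=n^{-c}$. So (18) and (9) give the third claim of (15). Since (15) does not involve the independent copy, it holds for almost every $w_0\in\Omega$ by Fubini's theorem.

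*Step 2: the score.* Fix such a $w_0$. Let $\hat N=K[n(P_n-P_0)]$ and $g_t=K\delta_t$, so that
$$
\hat N(t)=\sum_{i=1}^n\big(g_t(X_i)-P_0g_t\big).
$$
This process is centred and has the covariance $I(g_t,g_{t'})$ of $N$. By (8) and Lemma 1(i), $\|g_t\|_\infty\le C\sigma^2$ and $\|\hat N\|_{(n)}\le Cn\sigma$. Hence $\hat N$ oscillates by at most $\sigma/n$ on each fine cube from the proof of Lemma 2.

We use the following case of [8, Proposition 2.1]. Take i.i.d. centred vectors in $\mathbb R^p$ whose coordinates are bounded by $b_n\ge1$ and have variances in $[c,C]$. The probability that their normalised sum lies in any hyperrectangle differs from the corresponding Gaussian probability by at most $C(b_n^2\log^7(pn)/n)^{1/6}$.

Apply this to the vectors $\big(\sqrt n(g_{t_j}(X_i)-P_0g_{t_j})/\sigma\big)_j$, with $b_n=C\sqrt k$. The variance condition holds by Lemma 1(iii). Since $k/n=\sigma^2$, the error is at most $n^{-c}$. The discretisation in the proof of Lemma 2 then gives
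$$
\sup_{l,u}\big|P(l\le\hat N\le u)-P(l\le N\le u)\big|\le n^{-c}.
$$
Also $\operatorname{Var}P_0\hat N\le C/n$, by (7).

Put $\hat u=\hat N-Bw_0$. By (15) and the symmetry of $N$,
$$
\|f_0\hat u\|_\infty\approx\|f_0Z\|_\infty, \tag{19}
$$
and, outside an event of probability $n^{-c}$,
$$
\|\hat u\|_\infty\le C\sigma\sqrt{\log n},\qquad|P_0\hat u|\le n^{-c}\sigma. \tag{20}
$$

*Step 3: localisation.* Let $\beta'<\beta$. Comparison with a Gaussian wavelet series shows that $\Pi$ is concentrated on $C^{\beta'}$. So $w_0\sim\Pi$ satisfies $\|w_0\|_{C^{\beta'}}\le C\sqrt{\log n}$ with overwhelming probability. On that event $\|f_0\|_{C^{\beta'}}$ and $\|1/f_0\|_\infty$ are at most $n^{o(1)}$.

By Bernstein's inequality, a linear wavelet density estimator then has supremum-norm error at most $n^{-\beta'/(2\beta'+d)+o(1)}$ with overwhelming probability; compare [12, Section 5.1]. Take $\beta'$ close to $\beta$, take logarithms and subtract the integral. This gives an estimator $\check w$ with $\|\check w-w_0\|_\infty\le\rho/2$ with overwhelming probability under the joint law.

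If $w$ is a posterior draw, then $(w,X)$ has the same law as $(w_0,X)$. So $\|w-w_0\|_\infty\le\rho$ with overwhelming probability. Put $D=\{u:\|u\|_\infty\le\rho\}$. By (6), for almost every $w_0$ and all large $n$,
$$
\Pi(w-w_0\in D\mid X)\ge1-1/n\quad\text{outside an event of probability }1/n. \tag{21}
$$

*Step 4: Gaussian approximation.* In terms of $u=w-w_0$, the log-likelihood ratio is
$$
n(P_n-P_0)u-\tfrac12I(u,u)-\mathcal R(u),\qquad\mathcal R(u)=n\big(\log P_0e^u-P_0u-\tfrac12\operatorname{Var}_{f_0}u\big).
$$
Without the term $\mathcal R$, the posterior law of $u$ would be the law $G$ of $\hat u+Z$. Uniformly over $u\in D$,
$$
f_{w_0+u}=f_0(1+u-P_0u)+O(\rho^2). \tag{22}
$$
The derivative of $\mathcal R$ at $u$ in direction $h$ is $n\int h\,\{f_{w_0+u}-f_0(1+u-P_0u)\}$. Hence $\mathcal R$ is $Cn\rho^2$-Lipschitz on $D$ for the $L^2$-norm. Extend it from $D$ to a function $\tilde{\mathcal R}$ on $C(\mathcal X)$ with the same Lipschitz constant.

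By (7) and Gaussian concentration, $\tilde{\mathcal R}$ minus its mean is sub-Gaussian under $G$, with constant $C\sqrt n\rho^2=Cn^{-\nu/2}$. So the probability measure $\tilde G\propto e^{-\tilde{\mathcal R}}G$ is within $Cn^{-\nu/2}$ of $G$ in total variation.

Conditioned on $D$, the measure $\tilde G$ and the posterior coincide. On the events (20) and (21), both give $D$ mass at least $1-n^{-c}$. The posterior law of $u$ is therefore within $n^{-c}$ of $G$ in total variation.

Finally, $\rho^2\le n^{-\nu/2}\sigma$, and $P_0Z$ is negligible by (7). Together with (20) and (22), this verifies Lemma 5(a) with $\mu=f_0(1+\hat u)$ and $\omega=1/f_0$. Condition (b) is (19). $\square$
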